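\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb Z_{>0}}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\ua}{\underline{a}}
\newcommand{\bm}{\mathbf m}
\newcommand{\bg}{\mathbf g}
\newcommand{\bo}{\mathbf 0}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\title{Rigid Pham-Brieskorn rings over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta and Pal gave sufficient conditions for a Pham-Brieskorn surface over a field $k$ of characteristic $p\geq 0$ to be rigid. We determine, for every field $k$ and every $n\geq 3$, exactly which of the rings $k[X_1,\dots,X_n]/(X_1^{a_1}+\dots+X_n^{a_n})$ are rigid. The exponents may be divisible by $p$, so the rings need not be normal or have isolated singularities. The surfaces with exponents $(2,2m,2p^e)$, which Gupta and Pal left open, are rigid. For $n\geq 4$ and odd $p$ there is a further family of non-rigid rings. The obstruction to an exponential map is a parity invariant of algebraic cycles on spaces of truncated Laurent series solutions of the equation.

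\smallskip
\noindent
{\bf Keywords.} Pham-Brieskorn ring, exponential map, rigid domain, positive characteristic, Chow group.
\end{abstract}

\section{Introduction}

In this paper $k$ is any field, $p\geq 0$ is its characteristic and $\overline{k}$ is an algebraic closure. Rings are commutative with unity, and $B=A^{[1]}$ means that $B$ is a polynomial ring in one variable over $A$. When $p=0$, the only power of $p$ that we allow is $p^0=1$. A $k$-algebra is {\it rigid} if all its exponential maps (see subsection \ref{exp}) are trivial.

For $n\geq 3$ and $\ua=(a_1,\dots,a_n)\in\N^n$, the {\it Pham-Brieskorn ring} with exponents $\ua$ is
$$
B_{\ua}:=\frac{k[X_1,\dots,X_n]}{(f)},\qquad f:=X_1^{a_1}+\dots+X_n^{a_n}.
$$
Over an algebraically closed field of characteristic zero, it was conjectured in \cite{KZ} and \cite{FZ} that $B_{\ua}$ is rigid precisely when no exponent is $1$ and at most one exponent is $2$. Kaliman and Zaidenberg proved this for $n=3$ \cite[Lemma 4]{KZ}. Chitayat and Dubouloz \cite{CDu} completed the case $n=4$, which includes the Fermat cubic treated by Cheltsov, Park and Won \cite{CPW}. Further cases can be found in \cite{FM}, \cite{CD} and the survey \cite[Section 10]{Ch}.

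In positive characteristic, the rigidity of certain surfaces of this kind is a step in Gupta's negative solution of the Zariski Cancellation Problem for the affine $3$-space \cite{G}. This led Gupta and Pal \cite{GP} to ask which Pham-Brieskorn rings are rigid over an arbitrary field. Their result uses the sets
\begin{align*}
F_n&:=\{\ua\in\N^n \mid p\nmid \gcd(a_1,\dots,a_n)\},\\
T_n&:=\{\ua\in\N^n \mid \text{some $a_i$ is $1$, or at least two of the $a_i$ are $2$}\},\\
R_n&:=\{\ua\in\N^n \mid a_i=p^r \text{ and $p^r$ divides $a_j$, for some $i\neq j$ and $r\geq 0$}\},\\
S_3&:=\{(2,2m,2p^e)\mid m>1,\ e\geq 1,\ p\nmid 2m\}.
\end{align*}
The polynomial $f$ is absolutely irreducible exactly when $\ua\in F_n$. By \cite[Theorem B]{GP}, $B_{\ua}$ is non-rigid if $\ua\notin F_n$, if $\ua\in R_n$, or if $\ua\in T_n$ and $\sqrt{-1}\in k$; and for $n=3$ it is rigid if $\ua\in F_3\setminus(R_3\cup T_3\cup S_3)$. That theorem leaves open the set $S_3$, the set $T_3$ when $\sqrt{-1}\notin k$, and rigidity for $n\geq 4$.

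We settle all these cases. Write each exponent as $a_i=s_ip^{r_i}$ with $p\nmid s_i$, and put
$$
N_r:=\{i\mid r_i=r\},\qquad Q_r:=\sum_{i\in N_r,\ s_i=2}X_i^2 .
$$
We regard $Q_r$ as a quadratic form in the variables which occur in it. It is {\it isotropic} over $k$ if it has a non-trivial zero over $k$. A form in at most one variable is thus anisotropic. Let
$$
I_n(k):=\left\{\ua\in\N^n \ \middle|\
\begin{array}{l}\text{for some $r\geq 0$, $Q_r$ is isotropic over $k$}\\
\text{and $p^r$ divides at least three of the $a_i$}\end{array}\right\}.
$$
This set is empty for $p=2$. For odd $p$, the form $Q_r$ is isotropic if and only if it has at least three variables, or it has two variables and $\sqrt{-1}\in k$. Our results, valid for every field $k$ and every $n\geq 3$, are the following.

\medskip
\noindent
\textbf{Theorem A.} (Non-rigidity, Section \ref{ThmA})

\noindent
$B_{\ua}$ is non-rigid if $\ua\notin F_n$ or $\ua\in R_n\cup I_n(k)$ (Theorem \ref{nonrigid}).

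\medskip
\noindent
\textbf{Theorem B.} (Classification, Section \ref{ThmB})

\noindent
$B_{\ua}$ is rigid if and only if $\ua\in F_n\setminus(R_n\cup I_n(k))$ (Theorem \ref{main}).

\medskip

Theorem A is elementary and extends the constructions of \cite{GP}. It shows that their list of non-rigid rings is incomplete for $n\geq 4$, even over $\overline{k}$: for $p>3$ the tuple $(3,2p,2p,2p)$ lies in $I_4(k)$ and in $F_4\setminus(R_4\cup T_4)$.

Theorem B is the main result. For $k=\overline{k}$ and $p=0$ it specializes to the statement conjectured in \cite{KZ} and \cite{FZ}. An arbitrary field brings two further difficulties. When $p$ divides several exponents the singular locus has positive dimension, and it may be a divisor. Also, a rigid ring may become non-rigid over $\overline{k}$, so one cannot extend the ground field.

The proof uses an affine scheme $L$ of truncated Laurent series in $t^{-1}$ which solve $f=0$ to a given order. We construct a homomorphism $\varepsilon$ from the Chow group of $L$ to $\F_2$ which is $1$ on the main component of the locus of series without positive powers of $t$. It is built by treating the sets $N_0,N_1,\dots$ in turn. Passing to series in $t^2$ preserves $\varepsilon$ and halves all the bounds. By repeating this step we find that the main component cannot be moved into certain divisors of $L$, whereas a non-trivial exponential map moves it into one of them. The scheme $L$ is a finite-dimensional relative of jet schemes and of formal loop spaces (see \cite{KV}). The halving step is a form of Smith theory, modelled on localization in equivariant intersection theory \cite{EG2}.

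Section \ref{AS} contains two general lemmas on cycles, and Section \ref{app} gives some consequences of Theorem B. Stable rigidity, which is also studied in \cite{GP}, is not considered here.

\section{Preliminaries}

\subsection{Exponential maps}\label{exp}

An {\it exponential map} on a $k$-algebra $A$ is a $k$-algebra homomorphism $\phi=\phi_U:A\to A[U]$ such that $\phi_0=\mathrm{id}$ and $\phi_V\phi_U=\phi_{U+V}$, where $\phi_V(U)=U$. We write $\phi(b)=\sum_i\phi^{(i)}(b)U^i$ and $A^\phi=\{b\in A\mid \phi(b)=b\}$. The map is {\it trivial} if $A^\phi=A$. For the next two statements see \cite{Cr} or \cite[Section 2]{GP}.

\begin{lem}\label{props}
Let $\phi$ be a non-trivial exponential map on an affine $k$-domain $A$.
\begin{enumerate}[\rm(i)]
\item Every divisor in $A$ of a non-zero element of $A^\phi$ lies in $A^\phi$.
\item For $b\neq 0$, the leading coefficient of $\phi(b)$ lies in $A^\phi$.
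\item There are $h\in A^\phi\setminus\{0\}$ and $s\in A$ with $A_h=(A^\phi)_h[s]=(A^\phi)_h^{[1]}$.
\item $\phi$ extends to a non-trivial exponential map on the localization of $A$ at any multiplicative subset of $A^\phi\setminus\{0\}$.
\end{enumerate}
\end{lem}

Let $\deg$ be a $\Z$-valued degree function on an affine $k$-domain $A$. The corresponding filtration is {\it admissible} if, for some finite set of generators, every $b\in A$ is a linear combination of monomials in the generators of degree at most $\deg b$. The filtration coming from a $\Z$-grading is admissible, with $\gr(A)\cong A$. The following theorem is due to Derksen, Hadas and Makar-Limanov \cite[Theorem 2.6]{Cr}.

\begin{thm}\label{homog}
If a non-rigid affine $k$-domain $A$ has an admissible filtration, then $\gr(A)$ has a non-trivial exponential map $\phi$ which is homogeneous: there is $d\in\mathbb Q$ such that $\phi^{(i)}(\gr(A)_m)\subseteq \gr(A)_{m+id}$ for all $i$ and $m$.
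\end{thm}

\subsection{Chow groups modulo 2}\label{chow}

Schemes are quasi-projective over $k$. We put $\Ch_i(Z)=\mathrm{CH}_i(Z)\otimes\F_2$ and $\Ch(Z)=\bigoplus_i\Ch_i(Z)$. These groups depend only on $Z_{\rm red}$, and we identify schemes with the same reduction unless we say otherwise. Push-forward along a closed immersion is usually omitted from the notation.

For a regular function $g$ on $Z$ and a subvariety $W\subseteq Z$, let $g\cdot[W]$ be the cycle $\dv(g|_W)$ if $g|_W\neq 0$, and $0$ otherwise. This induces $g^!:\Ch(Z)\to\Ch(V(g))$. For $\bg=(g_1,\dots,g_c)$ put $\bg^!=g_c^!\cdots g_1^!$. We use the following facts from \cite[Chapters 1--3]{Fu}.

\begin{enumerate}[\rm({C}1)]
\item For $Z_0\subseteq Z$ closed, $\Ch(Z_0)\to\Ch(Z)\to\Ch(Z\setminus Z_0)\to 0$ is exact.
\item The maps $g^!$ commute with each other, with proper push-forward and with flat pull-back.
\item If $Z=Y\times\A^c$ and $\bg$ is the second projection, then $\bg^!$ is bijective, with inverse $\alpha\mapsto\alpha\times\A^c$.
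\item For Cartier divisors $\Delta,\Delta'$ on a variety of dimension $d+2$, one has $\Delta\cdot[\Delta']=\Delta'\cdot[\Delta]$ in $\mathrm{CH}_d(|\Delta|\cap|\Delta'|)$ \cite[Theorem 2.4]{Fu}.
\end{enumerate}

Let $\G$ be the multiplicative group. A {\it $\G$-scheme} is a scheme with a linearized action of $\G$. Its equivariant Chow groups modulo $2$ \cite{EG} are
$$
\Ch^\G_i(Z)=\Ch_{i+N}(Z_N)\quad (N\gg 0),\qquad Z_N=\big(Z\times(\A^{N+1}\setminus 0)\big)/\G .
$$
Let $\hbar$ be the first Chern class of the pull-back of $\mathcal O(1)$ under $Z_N\to\PP^N$. A homogeneous function $g$ of weight $d$ is a section of a line bundle on $Z_N$ with first Chern class $d\hbar$ modulo $2$. Intersection with this section defines $g^!$ on $\Ch^\G(Z)$; if $g=0$, it is multiplication by $d\hbar$. Facts (C1)--(C3) hold equivariantly, with $\A^c$ a representation of $\G$. If $Z$ is a variety of dimension $D$, then $\Ch^\G_D(Z)=\F_2\cdot[Z]$.

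Pull-back to $Z\times(\A^{N+1}\setminus 0)$ gives the forgetful map $\Ch_i^\G(Z)\to\Ch_i(Z)$, $\theta\mapsto\overline\theta$, which commutes with all the operations above. It is {\it surjective}, because $Z\times(\A^{N+1}\setminus 0)$ is the complement of the zero section in a line bundle over $Z_N$.

We shall also use Springer's theorem \cite[Chapter VII, Theorem 2.7]{La}.

\begin{thm}\label{springer}
Let $p\neq 2$. Every closed point of the projective quadric of an anisotropic quadratic form over $k$ has even degree.
\end{thm}

\section{Theorem A: Non-rigid Pham-Brieskorn rings}\label{ThmA}

Cases (i) and (ii) below are in \cite[Theorem B]{GP}. We include short proofs.

\begin{thm}\label{nonrigid}
For $n\geq 3$, the ring $B=B_{\ua}$ is non-rigid in each of the cases {\rm(i)} $\ua\notin F_n$, {\rm(ii)} $\ua\in R_n$, {\rm(iii)} $\ua\in I_n(k)$.
\end{thm}

\begin{proof}
(i) Write $\partial_i=\partial/\partial X_i$. After renumbering, $f=g^q$ with $q>1$ and $\partial_1g\neq 0$. The derivation $\partial=g^{q-1}\big((\partial_1g)\partial_2-(\partial_2g)\partial_1\big)$ kills $g$ and induces a non-zero derivation of $B$. As $2q-2\geq q$, we have $\partial^2=0$ and $\partial(b)\partial(b')=0$ for all $b,b'\in B$. So $b\mapsto b+\partial(b)U$ is a non-trivial exponential map.

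(ii) Say $a_1=q$ and $a_2=sq$ with $q=p^r$. Then $f$ is a polynomial in $X_1+X_2^s,X_3,\dots,X_n$. Hence $B$ is a polynomial ring in the image of $X_2$ over a subring.

(iii) Let $r$ be as in the definition of $I_n(k)$ and put $q=p^r$. Write $f=g^q+f_1$, where $g=\sum_{q\mid a_i}X_i^{a_i/q}$ and $f_1$ involves only the other variables. Here $p\neq 2$ and $Q_r$ splits off a hyperbolic plane. After a linear change of the variables of $g$ we thus have $g=Y_1Y_2+g_1(Y_3,\dots,Y_m)$ with $m\geq 3$. Set
\begin{align*}
\phi(Y_3)&=Y_3+Y_1U,\\
\phi(Y_2)&=Y_2-\big(g_1(Y_3+Y_1U,Y_4,\dots,Y_m)-g_1(Y_3,\dots,Y_m)\big)/Y_1,
\end{align*}
and let $\phi$ fix all the remaining variables. This exponential map of the polynomial ring fixes $g$ and $f_1$, so it descends to $B$. It is non-trivial there since $f\nmid Y_1$.
\end{proof}

\section{Some auxiliary results on cycles}\label{AS}

The first lemma allows us to discard an open set on which a system of equations is part of a system of coordinates.

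\begin{lem}\label{excision}
Let $\bg=(g_1,\dots,g_c)$ be regular functions on $Z$, let $Z_0\subseteq Z$ be closed, and put $Y=V(\bg)$ and $Y_0=Y\cap Z_0$. Suppose that $Z\setminus Z_0\cong(Y\setminus Y_0)\times\A^c$, with $\bg$ as the second projection and $Y\setminus Y_0$ as the zero section.
\begin{enumerate}[\rm(i)]
\item Push-forward induces an isomorphism
$$\Ch(Y_0)/\bg^!\Ch(Z_0)\longrightarrow\Ch(Y)/\bg^!\Ch(Z).$$
\item If all the data are $\G$-equivariant, with the $g_i$ homogeneous, then every class in $\Ch^\G(Y)$ is the sum of a class from $\Ch^\G(Y_0)$ and a class in $\bg^!\Ch^\G(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (C3), the map $\bg^!:\Ch(Z\setminus Z_0)\to\Ch(Y\setminus Y_0)$ is bijective, and so is its equivariant version. With (C1), this gives (ii) and the surjectivity in (i). For injectivity we use the following.

\smallskip
\noindent
{\bf Claim.} $\bg^!$ maps $\ker(\Ch(Z_0)\to\Ch(Z))$ onto $\ker(\Ch(Y_0)\to\Ch(Y))$.
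\smallskip

Taking the functions one at a time, we may assume that $\bg$ is a single function $g$. Let $\alpha$ be a $d$-dimensional cycle modulo $2$ on $Y_0$ with $\alpha=\sum_i\dv(u_i)$, where the $u_i$ are rational functions on $(d+1)$-dimensional subvarieties $V_i\subseteq Y$. Changing $\alpha$ within its class on $Y_0$, we may assume that no $V_i$ lies in $Y_0$. Let $W_i$ be the closure of $(V_i\setminus Y_0)\times\A^1$ in $Z$, and let $\widetilde u_i$ be the pull-back of $u_i$ to $W_i$. The cycle $\beta=\sum_i\dv(\widetilde u_i)$ restricts on $Z\setminus Z_0$ to the pull-back of $\alpha|_{Y\setminus Y_0}=0$. So $\beta$ is a cycle modulo $2$ on $Z_0$, and its class in $\Ch(Z)$ is zero.

Apply (C4) on $W_i$ to the Cartier divisors $\Delta$ of $g$ and $\Delta'$ of $\widetilde u_i$. The cycle $[\Delta]$ is $[V_i]$ plus components lying in $Y_0$, and $V_i\not\subseteq|\Delta'|$. Hence $\Delta'\cdot[\Delta]$ is represented by $\dv(u_i)$ plus principal divisors on subvarieties of $Y_0$. The class $\Delta\cdot[\Delta']$ is represented by $g\cdot\dv(\widetilde u_i)$. Moreover, every $(d+1)$-dimensional subvariety of $|\Delta|\cap|\Delta'|$ lies in $Y_0$. Therefore the cycle $g\cdot\dv(\widetilde u_i)-\dv(u_i)$ is a sum of principal divisors on subvarieties of $Y_0$. Summing over $i$ gives $g^!\beta=\alpha$ in $\Ch(Y_0)$, which proves the claim.

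Now let $\alpha\in\Ch(Y_0)$ be equal to $\bg^!\beta$ in $\Ch(Y)$, with $\beta\in\Ch(Z)$. By (C3), $\beta$ vanishes on $Z\setminus Z_0$, so it comes from some $\beta_0\in\Ch(Z_0)$. The class $\alpha-\bg^!\beta_0$ vanishes in $\Ch(Y)$. By the claim it lies in $\bg^!\Ch(Z_0)$, and hence so does $\alpha$.
\end{proof}

Call a $\G$-scheme $Z$ {\it good} if it has finitely many homogeneous regular functions of odd weight on whose common zero locus $Z^\ev$ the subgroup scheme $\mu_2\subset\G$ acts trivially. Every homogeneous function of odd weight then vanishes on $Z^\ev$, so $Z^\ev$ does not depend on the functions chosen. Affine $\G$-schemes are good, and so are stable locally closed subschemes of good ones.

\begin{lem}\label{even}
For good $\G$-schemes $Z$ there are homomorphisms $\sigma:\Ch^\G(Z)\to\Ch(Z^\ev)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $\sigma$ commutes with restriction to stable open subsets, and with push-forward along proper equivariant maps $\pi:Y\to Z$ such that $\pi^{-1}(Z^\ev)=Y^\ev$.
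\item Let $g$ be a homogeneous function. Then $\sigma(g^!\theta)=\sigma(\theta)$ if $g$ has odd weight, and $\sigma(g^!\theta)=(g|_{Z^\ev})^!\sigma(\theta)$ if $g$ has even weight.
\item $\sigma(\theta\times E)=\sigma(\theta)\times E^\ev$ for every representation $E$. If $\G$ acts trivially on a variety $Z$, then $\sigma[Z]=[Z]$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $\mu_2$ act trivially on a $\G$-scheme $Y$. In every characteristic, $P_N=(\A^{N+1}\setminus 0)/\mu_2$ is the complement of the zero section in $\mathcal O_{\PP^N}(-2)$, and the natural map $Y\times P_N\to Y_N$ is flat. Since $2\hbar=0$, (C1) and the projective bundle formula give
$$
\Ch(Y\times P_N)=\Ch(Y\times\PP^N)=\bigoplus_{l=0}^N\hbar^l\,\Ch(Y).
$$
For $\theta\in\Ch^\G(Y)$ write its pull-back as $\sum_l\hbar^l\theta_l$, and put $\kappa(\theta)=\sum_l\theta_l\in\Ch(Y)$. This is independent of $N\gg 0$, and $\kappa$ commutes with proper push-forward and flat pull-back.

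Let $g$ be a homogeneous function on $Y$. If its weight is even, the associated line bundle becomes trivial on $Y\times P_N$ and the section becomes the function $g$. So $\kappa g^!=g^!\kappa$. If its weight is odd, then $g=0$ and $g^!$ is multiplication by $\hbar$. So $\kappa g^!=\kappa$.

For a good $Z$, choose functions $\mathbf y$ of odd weight with zero locus $Z^\ev$ and put $\sigma=\kappa\circ\mathbf y^!$. By (C2) and the last paragraph, adding another function of odd weight to $\mathbf y$ does not change $\sigma$. Thus $\sigma$ is well defined, and (ii) follows in the same way. Statement (i) follows from (C2) by using the pull-backs of the functions $\mathbf y$. For (iii), add the coordinates of odd weight of $E$ to $\mathbf y$ and use (C3). The last assertion is immediate from the definition of $\kappa$.
\end{proof}

Note that $\sigma(\theta)$ may have components of several dimensions.

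\section{Theorem B: Rigid Pham-Brieskorn rings}\label{ThmB}

Let $e$ be the largest integer with $N_e\neq\varnothing$. In subsections \ref{loops}--\ref{moving} we allow $n\geq 2$, write $B=k[X_1,\dots,X_n]/(f)$ and assume:

\begin{enumerate}[\rm({H}1)]
\item $f$ is absolutely irreducible;
\item $s_i\geq 2$ for every $i$, except possibly when $N_e=\{i\}$;
\item every $Q_r$ is anisotropic over $k$.
\end{enumerate}
By (H1) we may number the variables so that $p\nmid a_1$. Put $a=\max_i a_i$.

\subsection{Truncated Laurent series}\label{loops}

For a ring $R$ and $y\in R((t^{-1}))$, let $[y]_j$ be the coefficient of $t^j$, and let $\deg y$ be the largest $j$ with $[y]_j\neq 0$ (with $\deg 0=-\infty$). Fix real numbers $\delta,M\geq 0$. Indices of coefficients are always integers. Consider the affine space of tuples $x=(x_1,\dots,x_n)$ with
\begin{equation}\label{shape}
x_i=\sum_{-M-a\delta\,\leq\,\nu\,\leq\,\delta}x_{i,\nu}t^\nu .
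\end{equation}
Let $\G$ act on it so that $x_{i,\nu}$ has weight $\nu$. For $h\in k[X_1,\dots,X_n]$, the function $[h(x)]_j$ then has weight $j$. We define stable closed subschemes
\begin{align*}
L=L(\delta,M)&:=\{x\mid \deg f(x)<-M\},\\
J&:=\{x\in L\mid \deg x_i\leq 0\text{ for all } i\},\\
Z_h&:=\{x\in L\mid [h(x)]_0=0\}.
\end{align*}

Taking constant terms gives a map $J\to\Spec B$, $x\mapsto x_0=(x_{i,0})_i$. For a tuple without positive powers of $t$ and $1\leq j\leq M$,
$$
[f(x)]_{-j}=\sum_i(\partial_if)(x_0)\,x_{i,-j}+(\text{a polynomial in the $x_{i,\nu}$ with $\nu>-j$}).
$$
Over the open subset of $\Spec B$ where $\partial_if\neq 0$, these equations can be solved successively for the $x_{i,-j}$. There the scheme defined by the equations of $J$ is the product of that open subset with a representation of $\G$. Consequently the part of this scheme above the smooth locus of $\Spec B$ is smooth and geometrically irreducible. Let $D$ be its dimension, and let $J^\circ$ be its dense open subset $\{x_{1,0}\neq 0\}$.

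In subsections \ref{loops}--\ref{halving}, a prime on one of the objects attached to $(\delta,M)$ denotes the same object for $(\delta/2,M/2)$. Replacing $t^2$ by $t$ gives identifications
\begin{equation}\label{half}
L^\ev=L',\qquad J^\ev=J',\qquad (J^\circ)^\ev=(J^\circ)',\qquad Z_h^\ev=Z_h'.
\end{equation}

\subsection{A parity invariant}\label{parity}

For $0\leq r\leq e+1$ let
$$
L_r:=\{x\in L\mid \deg x_i\leq 0\text{ whenever } r_i<r\},
$$
so that $L=L_0\supseteq L_1\supseteq\dots\supseteq L_{e+1}=J$ and $L_r^\ev=L_r'$. We shall construct retractions $\Ch(L_r)\to\Ch(L_{r+1})$.

If $N_r=\varnothing$, then $L_r=L_{r+1}$. The same is true if $r=e$, $N_e=\{i\}$ and $s_i=1$, because the equation of $L$ forces $\deg x_i^{a_i}\leq 0$ on $L_e$. Call the remaining $r\leq e$ {\it essential}. By (H2), $s_i\geq 2$ for all $i\in N_r$ when $r$ is essential.

Fix an essential $r$ and write
$$
q=p^r,\qquad g=\sum_{i\in N_r}X_i^{s_i},\qquad f=g^q+f_1 .
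$$
Let $E$ be the affine space of tuples $(x_i)_{i\in N_r}$ of the form \eqref{shape}. Let $S$ be the reduced $\G$-scheme of pairs consisting of a tuple $(x_i)_{i\notin N_r}$ of the form \eqref{shape} and a Laurent polynomial $w=\sum_{-M\leq j\leq a\delta}w_jt^j$, subject to
$$
\deg x_i\leq 0\ \text{ for } r_i<r,\qquad \deg\big(w^q+f_1(x)\big)<-M.
$$
Here $w_j$ has weight $j$, and we set $w_j=0$ for $j>a\delta$. We have $S^\ev=S'$.

If $p=0$, then $w=0$ and $S=\Spec k$. If $p>0$, then each summand $x_i^{a_i}$ of $f_1(x)$ either has degree at most $0$ or is a Laurent polynomial in $t^{pq}$. So for $j>0$ prime to $p$, the coefficient of $t^{jq}$ in $w^q+f_1(x)$ is $w_j^q$. In all cases,
\begin{equation}\label{w}
w_1=0\ \text{ on } S,\qquad\text{and}\qquad w_2=0\ \text{ on $S$ if } p\neq 2.
\end{equation}

For $j\geq -M$ consider the function $H_j=[g(x)]_j-w_j$ of weight $j$ on $E\times S$. The inequality $\deg(g(x)-w)<-M$ implies $\deg(g(x)^q-w^q)<-M$. Hence forgetting $w$ identifies the common zero locus of all the $H_j$ with $L_r$. For $c\in\{1,2\}$ put
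$$
K_c:=V(H_j\mid j>c)\subseteq E\times S,\qquad
\gamma_c:=(H_j)_{-M\leq j\leq c}^{\,!}:\Ch(K_c)\to\Ch(L_r).
$$
We use the same symbol for the equivariant version of $\gamma_c$ and for its versions on closed subschemes of $K_c$.

For a tuple of integers $\bm=(m_i)_{i\in N_r}$ with $0\leq m_i\leq\delta$, let $E(\bm)$, $K_c(\bm)$ and $L_r(\bm)$ be the closed subschemes of $E$, $K_c$ and $L_r$ defined by $\deg x_i\leq m_i$ for $i\in N_r$. Thus $L_r(\bo)=L_{r+1}$.

\begin{lem}\label{step}
Suppose that $s_im_i>c$ for some $i\in N_r$, and let $\bm^-$ be obtained from $\bm$ by lowering $m_i$ by one. Then $Z=K_c(\bm)$, $Z_0=K_c(\bm^-)$ and $\bg=(H_j)_{-M\leq j\leq c}$ satisfy the hypothesis of Lemma \ref{excision}, equivariantly.
\end{lem}

\begin{proof}
Put $s=s_i$, $m=m_i$ and $d=(s-1)m$. The set $Z\setminus Z_0$ is given by $x_{i,m}\neq 0$. For $j<sm$ we have
$$
[x_i^s]_j=s\,x_{i,m}^{s-1}\,x_{i,j-d}+(\text{a polynomial in the $x_{i,\nu}$ with $\nu>j-d$}),
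$$
while for $j\geq sm$ this coefficient involves at most $x_{i,m}$. Consider the coordinates $x_{i,j-d}$ with $-M\leq j\leq c$. They all occur in \eqref{shape}, since $d\leq a\delta$. They are different from $x_{i,m}$, since $c<sm$. They do not appear in any $H_j$ with $j>c$. Hence $Z\setminus Z_0$ is the product of a scheme in the other coordinates with the affine space on these coordinates. As $s\,x_{i,m}^{s-1}$ is invertible, replacing each $x_{i,j-d}$ by $H_j$ is a triangular change of coordinates on the second factor. All the functions involved are homogeneous.
\end{proof}

\begin{prop}\label{split}
For essential $r$, the map $\Ch(L_{r+1})\to\Ch(L_r)$ is injective and
$$\Ch(L_r)=\Ch(L_{r+1})\oplus\gamma_1\Ch(K_1).$$
\end{prop}

\begin{proof}
Start with all $m_i=\lfloor\delta\rfloor$ and lower the entries one at a time until $\bm=\bo$. Since $s_i\geq 2$, Lemma \ref{step} applies with $c=1$ at every step. By Lemma \ref{excision}(i), push-forward induces an isomorphism
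$$
\Ch(L_{r+1})/\gamma_1\Ch(K_1(\bo))\cong\Ch(L_r)/\gamma_1\Ch(K_1).
$$
By \eqref{w}, $H_1$ vanishes identically on $E(\bo)\times S$. Hence $\gamma_1$ is zero on $\Ch(K_1(\bo))$.
\end{proof}

Let $\rho_r:\Ch(L_r)\to\Ch(L_{r+1})$ be the projection given by Proposition \ref{split} if $r$ is essential, and the identity otherwise. It preserves dimension. Let $\varepsilon_{e+1}:\Ch(J)\to\F_2$ send a class to the coefficient of $[J^\circ]$ in its restriction to $J^\circ$. Define
$$
\varepsilon_r:=\varepsilon_{r+1}\circ\rho_r:\Ch(L_r)\to\F_2,\qquad \varepsilon:=\varepsilon_0 .
$$
Then $\varepsilon$ vanishes on $\Ch_i(L)$ for $i\neq D$, and the closure $\overline{J^\circ}$ of $J^\circ$ satisfies
\begin{equation}\label{one}
\varepsilon\big([\overline{J^\circ}]\big)=1.
\end{equation}

\begin{lem}\label{transfer}
If $k_1/k$ is a quadratic field extension, then $\varepsilon_r$ vanishes on the push-forward of $\Ch((L_r)_{k_1})$.
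\end{lem}

\begin{proof}
Proposition \ref{split} does not use (H3), so it also holds over $k_1$. By (C2), push-forward respects both summands, and hence commutes with the maps $\rho_r$. Finally, $(J^\circ)_{k_1}$ is integral and has degree $2$ over $J^\circ$.
\end{proof}

\subsection{Invariance under halving}\label{halving}

\begin{prop}\label{invariance}
For $0\leq r\leq e+1$ and $\theta\in\Ch^\G_D(L_r)$, we have
$\varepsilon_r(\overline\theta)=\varepsilon'_r(\sigma\theta)$.
\end{prop}

\begin{proof}
We use descending induction on $r$. Let $r=e+1$. Both sides depend only on the restriction of $\theta$ to $J^\circ$, which is a multiple of $[J^\circ]$. Now $J^\circ$ is the product of a variety with trivial action and a representation. So $\sigma[J^\circ]=[(J^\circ)']$ by Lemma \ref{even}(iii), and the assertion follows.

Let $r\leq e$. If $L_r=L_{r+1}$ there is nothing to prove, so assume that $r$ is essential and $\delta\geq 1$. Let $\bm^*$ have entry $1$ where $s_i=2$ and entry $0$ elsewhere. Starting from all $m_i=\lfloor\delta\rfloor$, lower $\bm$ to $\bm^*$ by steps to which Lemma \ref{step} applies with $c=2$. Then lower $\bm^*$ to $\bo$ using $c=1$. Lemma \ref{excision}(ii) gives
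\begin{equation}\label{decomp}
\theta=\theta_0+\gamma_1\alpha_1+\gamma_2\alpha_2,
\end{equation}
where $\theta_0\in\Ch_D^\G(L_{r+1})$, $\alpha_1\in\Ch^\G(K_1(\bm^*))$ and $\alpha_2\in\Ch^\G(K_2)$. We take $\alpha_1=0$ if $\bm^*=\bo$, which is always the case for $p=2$.

The assertion holds for $\theta_0$ by induction. Since $\gamma_2=\gamma_1H_2^!$, the images of the other two terms in $\Ch(L_r)$ lie in $\gamma_1\Ch(K_1)$, and so $\varepsilon_r$ vanishes on them. We now examine $\varepsilon_r'\circ\sigma$ on these two terms.

\smallskip
\noindent
{\bf The term $\gamma_2\alpha_2$.}
On $(E\times S)^\ev=E'\times S'$, the function $H_{2j}$ restricts to $H_j'$ and the $H_j$ with $j$ odd vanish. Hence $K_2^\ev=K_1'$, and Lemma \ref{even}(ii) gives
$$\sigma(\gamma_2\alpha_2)=\gamma_1'(\sigma\alpha_2).$$
This class is killed by $\rho_r'$, and hence by $\varepsilon'_r$.

\smallskip
\noindent
{\bf The term $\gamma_1\alpha_1$.}
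We may assume that $p\neq 2$ and that $Q_r$ has $m\geq 1$ variables. Let $C\subseteq\A^m$ be the cone $Q_r=0$ in the coordinates $x_{i,1}$ with $i\in N_r$ and $s_i=2$. On $E(\bm^*)\times S$ we have $H_2=Q_r((x_{i,1})_i)$ by \eqref{w}, and $H_j=-w_j$ for $j>2$. Therefore
$$
K_1(\bm^*)=C\times S_0\times E(\bo),\qquad S_0:=V(w_j\mid j>0)\subseteq S.
$$
By (C3), $\alpha_1=\beta\times E(\bo)$ with $\beta\in\Ch^\G(C\times S_0)$.

Let $\Gamma\subseteq\PP^{m-1}$ be the projective quadric of $Q_r$, and let $\widetilde C$ be the total space of $\mathcal O_\Gamma(-1)$. The map $\widetilde C\to C$ is proper and equivariant, and it is an isomorphism over $C\setminus 0$. By (C1), $\beta$ is the sum of a class on $0\times S_0$ and the push-forward of a class $\widetilde\beta\in\Ch^\G(\widetilde C\times S_0)$. The first summand contributes to \eqref{decomp} a class on $L_{r+1}$, which we absorb in $\theta_0$. So we may assume that $\beta$ is the push-forward of $\widetilde\beta$.

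The scheme $\widetilde C\times S_0$ is good, with $(\widetilde C\times S_0)^\ev=\Gamma\times S_0^\ev$. Let $\pi:\Gamma\times S_0^\ev\to S_0^\ev$ be the projection. By Lemma \ref{even},
\begin{equation}\label{quad}
\sigma(\gamma_1\alpha_1)=(H'_j)_{-M/2\leq j\leq 0}^{\,!}\Big(\pi_*(\sigma\widetilde\beta)\times E'(\bo)\Big).
\end{equation}

\noindent
{\it Case I: $p=0$.} Then $S_0=\Spec k$, and $\pi_*(\sigma\widetilde\beta)$ is the degree modulo $2$ of a zero-cycle on $\Gamma$. It vanishes by (H3) and Theorem \ref{springer}.

\noindent
{\it Case II: $p>2$.} A sum of three squares is isotropic over $\F_p$, so $m\leq 2$ by (H3). If $m=1$, then $\Gamma$ is empty. If $m=2$, then $\Gamma=\Spec k_1$ for the quadratic extension $k_1=k(\sqrt{-1})$. By (C2), the class \eqref{quad} is then a push-forward from $(L_r')_{k_1}$, and $\varepsilon_r'$ vanishes on it by Lemma \ref{transfer}.

\smallskip
Thus $\varepsilon_r'(\sigma\theta)=\varepsilon'_{r+1}(\sigma\theta_0)=\varepsilon_{r+1}(\overline{\theta_0})=\varepsilon_r(\overline\theta)$.
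\end{proof}

\begin{cor}\label{vanish}
Let $h\in k[X_1,\dots,X_n]\setminus(f)$. For all $\delta,M\geq 0$, the map $\varepsilon$ vanishes on the image of $\Ch(Z_h)\to\Ch(L)$.
\end{cor}

\begin{proof}
We use induction on the least integer $l\geq 0$ with $M+a\delta<2^l$. If $l=0$, then $L=J=\Spec B$ and $Z_h$ is a proper closed subset, so $\Ch_D(Z_h)=0$. Let $l>0$. Every class in $\Ch_D(Z_h)$ is $\overline\theta$ for some $\theta\in\Ch_D^\G(Z_h)$. By Lemma \ref{even}(i) and \eqref{half}, $\sigma\theta$ comes from $\Ch(Z_h')$. Proposition \ref{invariance} and the induction hypothesis give $\varepsilon(\overline\theta)=\varepsilon'(\sigma\theta)=0$.
\end{proof}

\subsection{The rational equivalence given by an exponential map}\label{moving}

\begin{thm}\label{criterion}
Under {\rm(H1)--(H3)}, the ring $B$ is rigid.
\end{thm}

\begin{proof}
Suppose that $\phi$ is a non-trivial exponential map on $B$, and put $A=B^\phi$. We shall find $h$, $\delta$ and $M$ such that the class of $\overline{J^\circ}$ in $\Ch(L)$ comes from $Z_h$. This contradicts \eqref{one} and Corollary \ref{vanish}.

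\smallskip
\noindent
{\bf Step 1: Lifting a translation.}
By Lemma \ref{props}(iii), $B_h=A_h[s]=A_h^{[1]}$ for some $h\in A\setminus\{0\}$ and $s\in B$. The algebra $A_h\cong B_h/(s)$ is finitely generated, and it is geometrically integral by (H1). After replacing $h$ by a non-zero multiple in $A$, we may therefore assume that $A_h$ and $B_h$ are smooth over $k$. Choose $b_1=h,b_2,\dots,b_l\in A$ with $A_h=k[b_1,\dots,b_l,h^{-1}]$. Lift $s$ and the $b_j$ to polynomials, denoted by the same letters. There are an integer $N\geq 0$ and polynomials $G_i$, $v_i$ such that
\begin{equation}\label{recover}
h^NX_i=G_i(b_1,\dots,b_l,s)+fv_i\qquad(1\leq i\leq n).
\end{equation}

Let $\psi:B_h\to B_h[U]$ be the $A_h$-algebra map with $\psi(s)=s+U$. Put $P=k[X_1,\dots,X_n]_h$. Choose lifts $\Phi_i\in P[U]$ of $\psi(X_i)$ with $\Phi_i|_{U=0}=X_i$. Then $f(\Phi)=uf$ for some $u\in P[U]$ with $u|_{U=0}=1$.

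Since $B_h$ is smooth, the $\partial_if$ generate its unit ideal. Applying $\psi$, we find $\xi_i\in P[U]$ with $\sum_i\xi_i\,(\partial_if)(\Phi)\equiv 1\pmod f$. Replace $\Phi_i$ by $\Phi_i+(1-u)f\xi_i$. We still have $\Phi_i|_{U=0}=X_i$, and now
\begin{equation}\label{lift}
f(\Phi)=f+f^2\eta,\qquad b_j(\Phi)=b_j+f\eta_j,\qquad s(\Phi)=s+U+f\eta_0
\end{equation}
for some $\eta,\eta_0,\dots,\eta_l\in P[U]$.

Fix an integer $\delta\geq 1$ bounding the $U$-degrees of the $\Phi_i$. Then fix an integer $M\geq 0$ which bounds the $U$-degrees of $\eta,\eta_0,\dots,\eta_l$ and is at least $\delta$ times the total degree of each of the polynomials $b_j$, $s$ and $v_i$.

\smallskip
\noindent
{\bf Step 2: A subvariety of $L\setminus Z_h$.}
Put $J_h=J\setminus Z_h$. This is the part of $J$ above $\Spec B_h$. By subsection \ref{loops}, its defining equations make it a smooth affine variety, and its closure is $\overline{J^\circ}$.

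Let $x$ be the universal point of $J_h$ and let $R=\mathcal O(J_h)[\lambda]$, with $\lambda$ an indeterminate. Since $h(x)$ is a unit of $R[[t^{-1}]]$, we may substitute $x$ for $X$ and $\lambda t$ for $U$ in $\Phi$. We obtain $y\in R((t^{-1}))^n$ with $\deg y_i\leq\delta$. From $\deg f(x)<-M$ and \eqref{lift} we get
\begin{equation}\label{bounds}
\begin{gathered}
\deg f(y)<-M,\qquad \deg\big(b_j(y)-b_j(x)\big)<0,\\
\deg\big(s(y)-s(x)-\lambda t\big)<0.
\end{gathered}
\end{equation}
Delete from $y$ all terms of degree less than $-M-a\delta$. This changes the value at $y$ of a polynomial of total degree $d$ by a series of degree less than $-M-a\delta+d\delta$. By the choice of $M$, the inequalities \eqref{bounds} remain true. In particular $[h(y)]_0=h(x_0)$ is a unit.

The truncated tuple thus defines a morphism $J_h\times\A^1\to L\setminus Z_h$, which for $\lambda=0$ is the inclusion of $J_h$. Let $W$ be the closure of its image in $L\setminus Z_h$. It is an affine variety. Let $z$ be its universal point. As the image is dense in $W$, \eqref{bounds} gives
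$$
\deg b_j(z)\leq 0\quad(1\leq j\leq l),\qquad \deg s(z)\leq 1.
$$
The regular function $\ell=[s(z)]_1$ on $W$ pulls back to $\lambda$. So $\ell\neq 0$, and $\ell$ vanishes on $J_h\subseteq W$.

\smallskip
\noindent
{\bf Step 3: The divisor of $\ell$.}
Put $R_0=\mathcal O(W)/(\ell)$; we do not assume that this ring is reduced. Over $R_0$ the series $b_j(z)$ and $s(z)$ have degree at most $0$. Also $\deg\big(f(z)v_i(z)\big)<0$ by the choice of $M$. The constant term of $h(z)$ is invertible, so $h(z)$ is a unit of $R_0[[t^{-1}]]$. Now \eqref{recover} shows that $\deg z_i\leq 0$ over $R_0$ for every $i$.

Hence the zero scheme of $\ell$ is a closed subscheme of $J_h$. It also contains the reduced scheme $J_h$, so the two are equal and $\dv(\ell)=[J_h]$. Thus $[J_h]=0$ in $\Ch(L\setminus Z_h)$. By (C1), the class of $\overline{J^\circ}$ in $\Ch(L)$ comes from $Z_h$, as required.
\end{proof}

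\subsection{Proof of Theorem B}

\begin{thm}\label{main}
Let $k$ be any field and $n\geq 3$. Then $B_{\ua}$ is rigid if and only if $\ua\in F_n\setminus(R_n\cup I_n(k))$.
\end{thm}

\begin{proof}
The condition is necessary by Theorem \ref{nonrigid}. Conversely, let $\ua\in F_n\setminus(R_n\cup I_n(k))$ and $B=B_{\ua}$. Then (H1) holds. If $s_i=1$, then $p^{r_i}$ divides no other exponent, because $\ua\notin R_n$. So $N_e=\{i\}$ in that case, and (H2) holds. If (H3) holds as well, Theorem \ref{criterion} applies.

Suppose that some $Q_r$ is isotropic. Then $p\neq 2$, and $p^r$ divides exactly two of the exponents, because $\ua\notin I_n(k)$. Hence $r=e\geq 1$, $\sqrt{-1}\in k$, and we may assume that $N_e=\{n-1,n\}$ with $a_{n-1}=a_n=2q$, where $q=p^e$. For $r'<e$ the form $Q_{r'}$ has at most one variable, since otherwise $\ua$ would lie in $I_n(k)$. After a linear change of variables,
$$
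B=k[X_1,\dots,X_{n-2},Y,Z]\big/\big(X_1^{a_1}+\dots+X_{n-2}^{a_{n-2}}+(YZ)^q\big).
$$
Grade $B$ by $\deg X_i=0$, $\deg Y=1$ and $\deg Z=-1$, and let $y$ be the image of $Y$.

If $B$ is non-rigid, Theorem \ref{homog} gives a non-trivial homogeneous exponential map $\phi$ on $B$. By the symmetry between $Y$ and $Z$, we may assume that the number $d$ in that theorem is non-negative. Then each $\phi^{(i)}(y)$ is zero or homogeneous of positive degree, so it lies in $yB$. By Lemma \ref{props}(i) and (ii), $y\in B^\phi$. By Lemma \ref{props}(iv), the $k(y)$-algebra
$$
B\otimes_{k[y]}k(y)\cong k(y)[X_1,\dots,X_{n-2},V]\big/\big(X_1^{a_1}+\dots+X_{n-2}^{a_{n-2}}+V^q\big),
$$
where $V=yZ$, is non-rigid.

However, this algebra satisfies (H1)--(H3) over $k(y)$. Indeed, one of $a_1,\dots,a_{n-2}$ is prime to $p$, which gives (H1); for $n=3$, note that $a_1$ and $q$ are coprime. The exponent $q$ is the only one divisible by $p^e$, which gives (H2). Each of the quadratic forms has at most one variable, which gives (H3). This contradicts Theorem \ref{criterion}.
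\end{proof}

\section{Applications}\label{app}

We begin with the case of surfaces. It completes \cite[Theorem B]{GP}, as well as the result of \cite[Section 6]{GP} on $B_{(2,2,c)}$ for odd $c$.

\begin{cor}
Let $(a,b,c)\in F_3\setminus R_3$. Then $B_{(a,b,c)}$ is non-rigid if and only if one of the following holds:
\begin{enumerate}[\rm(i)]
\item two of $a,b,c$ are equal to $2$, and $-1$ is a square in $k$;
\item $a=b=c=2$, and $-1$ is a sum of two squares in $k$.
\end{enumerate}
In particular, $B_{(a,b,c)}$ is rigid for every $(a,b,c)\in S_3$.
\end{cor}

\begin{proof}
For a triple in $F_3$, only $r=0$ can occur in the definition of $I_3(k)$. Conditions (i) and (ii) describe when $Q_0$ is isotropic. For $p=2$ neither can occur outside $R_3$. Now apply Theorem \ref{main}.
\end{proof}

The next result extends the statement of \cite[Section 6]{GP} on translates of Pham-Brieskorn surfaces, by the same homogenization argument.

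\begin{prop}
Let $n\geq 3$ and $\ua\in F_n\setminus(R_n\cup I_n(k))$. Let $g\in k[X_1,\dots,X_n]$ be a linear combination of monomials $X_1^{\nu_1}\cdots X_n^{\nu_n}$ with $\sum_i\nu_i/a_i<1$. Then $A=k[X_1,\dots,X_n]/(f+g)$ is a rigid domain.
\end{prop}

\begin{proof}
Give $X_i$ the degree $a_1\cdots a_n/a_i$. The leading form of $f+g$ is $f$, so the induced filtration on $A$ has associated graded ring $B_{\ua}$. This is a domain. Hence $A$ is a domain, and the filtration comes from a degree function and is admissible. Apply Theorems \ref{homog} and \ref{main}.
\end{proof}

Finally, we consider higher-dimensional analogues of the threefolds $X^mY+T^{sp^r}+Z^{p^e}=0$ which occur in \cite{G} and \cite{GP}.

\begin{prop}
Let $n\geq 3$, $l\geq 1$ and $\ua\in F_n\setminus(R_n\cup I_n(\overline{k}))$. Then every exponential map on
$$
A=k[X_1,\dots,X_n,Y]/(X_1^{a_1}Y^l+X_2^{a_2}+\dots+X_n^{a_n})
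$$
which fixes the image $y$ of $Y$ is trivial.
\end{prop}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k(y)$. The ring $A$ is torsion-free over $k[y]$, so it embeds in $A\otimes_{k[y]}\Omega$. An exponential map fixing $y$ extends to this $\Omega$-algebra, which becomes $B_{\ua}$ over $\Omega$ after rescaling $X_1$. Since $I_n(\Omega)=I_n(\overline{k})$, the extension is trivial by Theorem \ref{main}.
\end{proof}

\end{document}
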